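# Coulomb's law for the dimer model in three and more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2003 Huse, Krauth, Moessner and Sondhi predicted that the dimer model on $\mathbb Z^d$, $d\ge3$, is in a Coulomb phase. Two monomers should attract with potential of order $|x|^{2-d}$, dimer correlations should decay like $|x|^{-d}$, and the flux through a torus of side $L$ should have variance of order $L^{d-2}$. We establish these three exponents by bounds that match up to constants. The monomer bounds match at every site when the model is obtained as the close-packing limit of the monomer–dimer model. The dimer bounds match after summation in a hyperplane. The starting point is to superimpose a matching on its own mirror image.

## 1. Introduction

### Definitions

Fix $d\ge3$. Constants $c,K>0$ depend only on $d$ and may change from line to line. We write $|x|$ for the maximum norm and $\|f\|$ for the $\ell^2$ norm. A site $x$ is *even* or *odd* according as $\varepsilon_x=(-1)^{x_1+\dots+x_d}$ is $1$ or $-1$.

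Let $\mathbb T=(\mathbb Z/L\mathbb Z)^d$ with $L\ge4$ even, and let $\lambda\ge0$. For $A\subset\mathbb T$, give a matching of $\mathbb T\setminus A$ the weight $\lambda^k$, where $k$ is the number of vertices of $\mathbb T\setminus A$ it leaves uncovered. Let $Z(A)$ be the total weight and $Z=Z(\emptyset)$. Let $\mu_A$ be the measure given by these weights divided by $Z$. For $\lambda=0$, the probability measure $\mathbb P=\mu_\emptyset$ is uniform on perfect matchings.

A *limit state* is a family $(\mu_A)$, indexed by finite $A\subset\mathbb Z^d$, that is a local weak limit along a sequence with $L\to\infty$ and $\lambda\to0$. Limit states exist because $Z(A)\le Z$ (Lemma 8). The same bound shows that in the limit $\mu_A$ is supported on perfect matchings of $\mathbb Z^d\setminus A$. There are two standard constructions:

* a *periodic state*: $\lambda=0$, and $L\to\infty$ along a subsequence;
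* a *close-packing limit*: first $L\to\infty$ at fixed $\lambda>0$, then $\lambda\downarrow0$ along a subsequence.

For $\lambda>0$ the monomer–dimer model on $\mathbb Z^d$ has a unique Gibbs measure [vdB]; see also [HL]. So the first limit in the second construction exists and can equally be taken along boxes.

Let $n_i(x)$ be the indicator that the edge $\{x,x+e_i\}$ is present. The monomer and dimer correlations are
$$C(x)=\text{total mass of }\mu_{\{0,x\}}\quad(x\text{ odd}),\qquad \Gamma(x)=\operatorname{Cov}\big(n_1(0),n_1(x)\big).$$
We put $C(x)=0$ for even $x$. The *current* is $J_i(x)=\varepsilon_xn_i(x)$, and the *flux* on the torus is $\Phi=\sum_{x:\,x_1=0}J_1(x)$.

### The problem and previous results

On the basis of a gauge-field heuristic and simulations in $d=3$, Huse, Krauth, Moessner and Sondhi [HKMS] predicted a Coulomb phase for all $d\ge3$. In our notation:

1. $C(x)$ tends to a constant $m>0$, and the potential $-\log(C(x)/m)$ is attractive and of order $|x|^{2-d}$.
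2. $\varepsilon_x\Gamma(x)$ has the dipolar form $\text{const}\cdot(dx_1^2-|x|_2^2)/|x|_2^{d+2}$.
3. $\operatorname{Var}\Phi$ is of order $L^{d-2}$.

The best previous results concern the positivity of $m$. Salmhofer and Seiler [SS] proved an infrared bound and long-range order for $d\ge4$. Taggi [T] proved for all $d\ge3$ that on the torus $C$ is bounded below on average, and at odd points of the axes up to distance $cL$. (For $d=3$ one needs the corrected version of [T].) Lees and Taggi [LT] proved monotonicity along the axes. Quitmann and Taggi [QT] obtained macroscopic double-dimer loops, and Klippel, Taggi and Wu [KTW] recently extended these results to general weights. Chandgotia, Sheffield and Wolfram [CSW] proved a large deviation principle for the current in $d=3$.

The infrared bound controls averages of $C-m$ from above. To my knowledge, no power-law lower bound on $C-m$ or on $\Gamma$ was known in any dimension $d\ge3$, so exponential decay had not been excluded. The order of $\operatorname{Var}\Phi$ was also unknown.

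### New results

**Theorem 1 (Coulomb's law).** *In every limit state, $C(x)$ tends to a limit $m\ge c$ as $x\to\infty$ through odd sites.*

*(a) In every close-packing limit, for all odd $x$,*
$$c\,|x|^{2-d}\le C(x)-m\le K|x|^{2-d}.$$

*(b) In every limit state, including periodic states, the lower bound holds for all odd $x$. Moreover $C(x)-m\le K\delta^{1-d}|x|^{2-d}$ whenever at least $d-1$ coordinates satisfy $|x_j|\ge\delta|x|$. If $d=3$, then $C(x)-m\le K|x|^{-1}\log(1+|x|)$ for all odd $x$.*

Let $H=\{x:x_1=0\}$. For $u\in H$, let $D_u=J_1(u)+J_1(u-e_1)$ be the current through $u$. For $v\in H\setminus\{0\}$ put
$$q(v)=-\mathbb E[D_0D_v]=2\varepsilon_v\big(\Gamma(v+e_1)-\Gamma(v)\big).$$
The dipolar form predicts that $q(v)$ is positive and of order $|v|^{-d}$.

**Theorem 2 (dipolar correlations).** *In every limit state $q\ge0$, and for all $R\ge1$ and all odd $n\ge1$,*
$$\frac cR\le\sum_{v\in H,\ |v|\ge R}q(v)\le\frac KR,\qquad\qquad \Gamma(ne_2)\ge c\,n^{-d}.$$

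**Theorem 3 (flux).** *For a uniform perfect matching of $\mathbb T$ and all large even $L$,*
$$cL^{d-2}\le\operatorname{Var}\Phi\le KL^{d-2}.$$

We do not prove asymptotics with exact constants, uniqueness of the limit state, or a pointwise upper bound of order $|x|^{-d}$ on $\Gamma$. In periodic states the sharp upper bound on $C-m$ is proved only in the directions stated in (b).

### Method

Perkinson [P] superimposes a tiling of the Möbius band on its mirror image. A cycle that meets the mirror is symmetric, meets the mirror exactly twice, and can be switched without changing the superposition. Related devices occur in Ciucu's factorization theorem [Ci] and in the pocket algorithm [KM].

This idea does not need planarity. In Section 2 it gives a dimer analogue of the Messager–Miracle-Solé inequality [MM], and it shows that $q$ is a probability. These two facts turn averaged estimates into pointwise and tail estimates.

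The averaged estimates come from reflection positivity [FSS, FILS]. We prove a new infrared bound for the current (Lemma 8). We then prove an uncertainty inequality in the spirit of [PS] (Proposition 9), which forces the monomer and current infrared bounds both to be sharp.

## 2. A matching and its mirror image

Consider a finite bipartite graph with a colour-preserving involutive automorphism $\tau$. We call $\tau$ a *mirror* if the vertex set is a disjoint union $U\cup F\cup\tau U$, where $F$ is the set of fixed vertices and no edge joins $U$ to $\tau U$.

On $\mathbb T$, the maps $x_j\mapsto2a-x_j$ with $a\in\mathbb Z$ are mirrors, with $F=\{x_j=a\}\cup\{x_j=a+L/2\}$. On a cube in $\mathbb Z^d$ centred on a hyperplane $x_i-x_j=a$, the reflection in that hyperplane is also a mirror.

For a matching $M$, the components of $M\triangle\tau M$ are alternating cycles and paths, where an isolated vertex counts as a path. The map $\tau$ permutes them, so a component meeting $F$ is $\tau$-invariant. For a component $P$, the *switch*
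$$M'=M\triangle(P\cup\tau P)$$
is a matching that agrees with $\tau M$ on $P\cup\tau P$ and with $M$ elsewhere. It satisfies
$$|M'|=|M|,\qquad M'\triangle\tau M'=M\triangle\tau M.\tag{1}$$

**Lemma 4.** *Let $\tau$ be a mirror. If $y\in U$ and $x\notin U$ have opposite colours, then $Z(\{x,y\})\le Z(\{x,\tau y\})$ for every $\lambda\ge0$.*

*Proof.* Let $M$ be a matching avoiding $x$ and $y$. The component $P$ of $y$ in $M\triangle\tau M$ is a path with endpoint $y$. We claim that $x\notin P\cup\tau P$. Since $M$ avoids $x$, the vertex $x$ could only be an endpoint.

If $P$ meets $F$, then $P=\tau P$ has endpoints $y$ and $\tau y$, and neither has the colour of $x$.

Otherwise $P\subset U$, so $x\notin P$. If $x\in\tau P$, then $P$ runs from $y$ to $\tau x$. It starts with an edge of $\tau M$ and ends with an edge of $M$, so it has even length. This is impossible because $y$ and $\tau x$ have opposite colours.

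Thus the switch $M'$ avoids $x$ and $\tau y$. By (1), the map $M\mapsto M'$ preserves weights and is injective. ∎

Apply this on the torus with the mirror at $a=x_j+1$, and pass to the limit. In every limit state, $C(x+2e_j)\le C(x)$ when $x_j\ge0$. By symmetry,
$$C(y)\le C(x)\quad\text{if }y-x\in(2\mathbb Z)^d\text{ and }|y_j|\ge|x_j|\text{ for all }j.\tag{2}$$

In a close-packing limit we may work in cubes and use diagonal mirrors too. If $y_1\ge y_j\ge1$ with $j\ne1$, the mirror $x_1-x_j=y_1-y_j+1$ gives $C(y+e_1-e_j)\le C(y)$. Iterating and using (2), we find that in a close-packing limit
$$C(ne_1)\le C(y)\quad\text{for odd }n\text{ and odd }y\text{ with }|y|_1\le n.\tag{3}$$

**Lemma 5.** *In every limit state $q\ge0$. There is $q_*\ge0$ such that for all finitely supported $f:H\to\mathbb R$, the sum $D(f)=\sum_uf(u)D_u$ satisfies*
$$\mathbb E\,D(f)^2=q_*\|f\|^2+\tfrac12\sum_{v\ne0}q(v)\,\|f-f(\cdot+v)\|^2.\tag{4}$$

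*Proof.* Work first on the torus, with the mirror $x_1\mapsto-x_1$. For $u\in H$, we have $D_u\ne0$ exactly when $u$ is not isolated in $M\triangle\tau M$. In that case its component contains both edges $\{u,u\pm e_1\}$.

Suppose $D_0\ne0$, and let $P$ be the component of $0$. Then $\tau$ acts on $P$ as a nontrivial automorphism fixing $0$. So either $P$ is a path with one fixed vertex, or it is an even cycle with exactly two.

Switching $P$ is a weight-preserving involution. It reverses $D_0$ and preserves $D_v$ for $v\notin P$. Hence the event $v\notin P$ contributes nothing to $\mathbb E[D_0D_v]$.

Suppose instead that $P$ contains $v\in H\setminus\{0\}$. Orient the edges of $M$ from even to odd and those of $\tau M$ from odd to even. This orients the cycle $P$, which passes through each $u\in P\cap H$ in the direction $D_ue_1$. The two arcs between $0$ and $v$ lie on opposite sides of the mirror, so $D_0D_v=-1$.

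Therefore $q(v)=\mathbb P(v\in P)\ge0$ and $\sum_vq(v)\le\mathbb E D_0^2$. Both inequalities pass to the limit. With $q_*=\mathbb ED_0^2-\sum_vq(v)$, identity (4) follows by expanding the square. ∎

## 3. Two infrared bounds

### Reflection positivity

As in [SS], we encode matchings by polynomials. Take the commutative complex algebra generated by variables $\sigma_x$, $x\in\mathbb T$, with $\sigma_x^2=0$. Write $\sigma_A=\prod_{x\in A}\sigma_x$, and let $[X]$ be the coefficient of $\sigma_{\mathbb T}$ in $X$. Put
$$w=\prod_x(1+\lambda\sigma_x)\prod_{\text{edges }xy}(1+\sigma_x\sigma_y),\qquad\langle X\rangle=[Xw]/Z.$$
Then $\langle\sigma_A\rangle$ is the mass of $\mu_A$. Inserting factors $\sigma_x\sigma_{x+e_i}$ for distinct edges inserts the indicators $n_i(x)$ under $\mu_A$.

A *half* is a set $\Lambda=\{a<x_j\le a+L/2\}$. The reflection $\theta:x_j\mapsto2a+1-x_j$ exchanges $\Lambda$ with its complement. Unlike a mirror, it reverses colours. Let it act antilinearly on the algebra by $\theta\sigma_x=\sigma_{\theta x}$.

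If $X,Y$ are supported in $\Lambda$, then $[X\theta Y]=[X]_\Lambda\overline{[Y]_\Lambda}$, where $[\,\cdot\,]_\Lambda$ is the coefficient of $\sigma_\Lambda$. Let $w_\Lambda$ be the product of the factors of $w$ supported in $\Lambda$. Expanding the factors $1+\sigma_x\theta\sigma_x$ that cross the boundary gives
$$\langle X\theta Y\rangle=Z^{-1}\sum_B[Xw_\Lambda\sigma_B]_\Lambda\,\overline{[Yw_\Lambda\sigma_B]_\Lambda},$$
where $B$ runs over sets of boundary vertices of $\Lambda$. So $\|X\|_\theta=\langle X\theta X\rangle^{1/2}$ is a seminorm on each half, and
$$|\langle XY\rangle|\le\|X\|_\theta\|Y\|_\theta\quad\text{for }X,Y\text{ supported in opposite halves.}\tag{5}$$
In a limit state the same holds for half-spaces.

The next lemma is the standard step in proofs of Gaussian domination [FILS].

**Lemma 6.** *Let $\mathcal Z(s)$ be a function of labellings $s$ of an even torus of any dimension. For each half, let $s^+$ and $s^-$ be the $\theta$-symmetric labellings that agree with $s$ on that half and on its complement. If always $|\mathcal Z(s)|^2\le|\mathcal Z(s^+)\mathcal Z(s^-)|$, then $|\mathcal Z|$ is bounded by its supremum over constant labellings.*

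*Proof.* Restrict to the finitely many labels of a given labelling. We may assume the maximum of $|\mathcal Z|$ is positive. Among the maximizers, choose $s$ with the fewest edges whose ends have different labels. If there is such an edge, take a half whose boundary cuts it. Then $s^+$ and $s^-$ are both maximizers, and one has fewer such edges. So $s$ is constant. ∎

### Monomers

Let $\gamma(k)=d^{-1}\sum_j\cos k_j$ and $\boldsymbol\pi=(\pi,\dots,\pi)$. The infrared bound and long-range order below are due, apart from constants, to [SS, T]. We include a short proof that covers $d=3$. A similar use of rotations for the Ising model appears in [Q].

**Lemma 7.** *On the torus, for $k\ne0,\boldsymbol\pi$,*
$$|\hat C(k)|\le\frac{1-2C(e_1)}{2d\,(1-|\gamma(k)|)}.$$
*Moreover $m_{L,\lambda}=2L^{-d}\sum_xC(x)$ is at least $c$ for $L$ large and $\lambda$ small.*

*Proof.* Let $s_x=\sigma_x$ for all $x$, or $s_x=\mathrm i\varepsilon_x\sigma_x$ for all $x$. In both cases $\theta s_x=s_{\theta x}$, and $s_xs_y=\sigma_x\sigma_y$ on edges. For real $h$, write $\delta=h_x-h_y$ on an edge $xy$, and replace its factor in $w$ by
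$$\cos\delta\,(1+s_xs_y)+\sin\delta\,(s_x-s_y)=a_xa_y+b_xb_y,$$
where $a_x=\cos h_x+s_x\sin h_x$ and $b_x=-\sin h_x+s_x\cos h_x$. Let $\mathcal Z(h)$ be the coefficient of $\sigma_{\mathbb T}$ in the resulting product.

Expanding the factors that cross the boundary of a half and using Cauchy–Schwarz verifies the hypothesis of Lemma 6. Constant $h$ gives $Z$. Hence $|\mathcal Z(h)|\le Z$.

For small $h$, with $t=\tan\delta$, the edge factor equals
$$\cos\delta\,(1+s_xs_y)(1+t^2s_xs_y)(1+ts_x)(1-ts_y).$$
Take $h_x=\eta\cos(k\cdot x)$ with $k\ne0,\boldsymbol\pi$. The term of first order in $\eta$ vanishes, and
$$\frac{\mathcal Z(h)}Z=1-\Big(\frac12-C(e_1)\Big)\sum_{\text{edges}}\delta^2+\frac12\sum_{x,y}\langle s_xs_y\rangle\,\Delta h(x)\Delta h(y)+O(\eta^3),$$
where $\Delta$ is the graph Laplacian. The second-order term is real, so it is nonpositive. The average of $\langle s_xs_y\rangle$ over the two choices of $s$ is $C(x-y)$. Since $-\Delta h=2d(1-\gamma(k))h$, we get
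$$2d(1-\gamma(k))\,\hat C(k)\le1-2C(e_1).$$
The first claim follows because $\hat C(k+\boldsymbol\pi)=-\hat C(k)$.

Next,
$$C(e_1)=m_{L,\lambda}+L^{-d}\sum_{k\ne0,\boldsymbol\pi}\gamma(k)\hat C(k),\qquad 2d\,C(e_1)=1-\lambda\langle\sigma_0\rangle,$$
and $\langle\sigma_0\rangle\le1$ by Lemma 8 below. Write $\int$ for the normalized integral over $[-\pi,\pi]^d$. Then $r_d=\int\gamma^2/(1-\gamma^2)$ is the expected number of returns of simple random walk. By Cauchy–Schwarz,
$$\int\frac{|\gamma|}{1-|\gamma|}=\int\frac{\gamma^2+|\gamma|}{1-\gamma^2}\le r_d+\sqrt{r_d(1+r_d)}.$$
Riemann sums converge since $d\ge3$, so
$$\liminf_{L\to\infty,\ \lambda\to0} 2d\,m_{L,\lambda}\ge1-\Big(1-\frac1d\Big)\Big(r_d+\sqrt{r_d(1+r_d)}\Big).$$
We have $r_3<0.52$ and $r_4<0.25$ [Mo], and $r_d$ decreases in $d$ by Jensen's inequality. So the right side is positive. ∎

Taking weak limits of the Fourier measures, every limit state has a number $m\ge c$ such that $C^\circ=C-m\mathbf 1_{\rm odd}$ satisfies
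$$C^\circ(x)=\int e^{\mathrm ik\cdot x}\,\widehat{C^\circ}(k),\qquad|\widehat{C^\circ}|\le\frac K{1-|\gamma|}.\tag{6}$$
By the Riemann–Lebesgue lemma, $C^\circ(x)\to0$ as $x\to\infty$. Then (2) gives $C^\circ\ge0$.

### Currents

For real $g$, write $J_i(g)=\sum_xg(x)J_i(x)$. Define
$$S_jf(x)=2f(x)+f(x+e_j)+f(x-e_j),\qquad\nabla_jf(x)=f(x+e_j)-f(x).$$

**Lemma 8.** *On the torus, for every $A$, every $i\ne j$ and every real $f$,*
$$Z(A)\le Z,\qquad\mu_A\big[J_i(S_jf)^2\big]\le K\|f\|^2.$$
*The second bound passes to limit states for finitely supported $f$.*

*Proof.* Splitting $f$ in two, we may assume that it is supported on a set $E$ consisting of all $x$ with $x_i$ of one given parity. The edges $\{x,x+e_i\}$ with $x\in E$ are disjoint and cover $\mathbb T$. Put $\eta_x=\sigma_x\sigma_{x+e_i}$ and $x'=x+e_j$. For $h:E\to\mathbb R$ define
$$\mathcal Z(A,h)=\Big[\sigma_A\,w\prod_{x\in E}\exp\Big(-\eta_x\eta_{x'}-\tfrac12(\eta_x-h_x-\eta_{x'}+h_{x'})^2\Big)\Big].$$
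Since $\eta_x^2=0$, the exponent equals $\delta(\eta_x-\eta_{x'})-\delta^2/2$, where $\delta=h_x-h_{x'}$. With $a_x=2h_x-h_{x+e_j}-h_{x-e_j}$, it follows that
$$\mathcal Z(A,h)=Z\,e^{-\|\nabla_jh\|^2/2}\;\mu_A\Big[\prod_{x\in E}\big(1+a_xn_i(x)\big)\Big].\tag{7}$$

Regard $(A,h)$ as a labelling of the cycle $\mathbb Z/L\mathbb Z$, in which the label of $t$ is the restriction of $(A,h)$ to $\{x_j=t\}$. Take a half in direction $j$. The factors crossing its boundary fall into groups, one for each boundary vertex $x\in E$ of the half. With $y=x+e_i$, $u=\eta_x-h_x$ and $v=\theta\eta_x-h_{\theta x}$, the group is
$$(1+\sigma_x\theta\sigma_x)(1+\sigma_y\theta\sigma_y)(1-\eta_x\theta\eta_x)\,e^{-(u-v)^2/2}.$$
The negative term cancels the product of the two crossing dimers, so this equals
$$(1+\sigma_x\theta\sigma_x+\sigma_y\theta\sigma_y)\sum_{k\ge0}\frac{(u^ke^{-u^2/2})(v^ke^{-v^2/2})}{k!}.$$
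This is a sum, with nonnegative coefficients, of an expression on one side times the same expression on the other. Cauchy–Schwarz therefore gives the hypothesis of Lemma 6.

For a constant labelling, $\nabla_jh=0$ and $A$ is a union of lines in direction $j$. These lines are even cycles and have perfect matchings, so $\mathcal Z(A,h)=Z(A)\le Z$. Hence $|\mathcal Z(A,h)|\le Z$ for all $(A,h)$. The case $h=0$ is the first claim.

For the second, scale $f$ so that $\|f\|=1/8$, and take $h=\pm\varepsilon f$. Then $a=\pm\varepsilon S_jf$, $\|a\|\le1/2$ and $\|\nabla_jh\|\le1/4$. Since $1+t\ge e^{t-t^2}$ for $|t|\le1/2$, (7) gives
$$\mu_A\big[e^{\pm J_i(S_jf)}\big]\le e^{1/4+1/32}.$$
Now use $t^2\le e^t+e^{-t}$. ∎

### Two consequences of reflection positivity

Inside $\langle\cdot\rangle$ we let $J_i(x)$ stand for $\varepsilon_x\sigma_x\sigma_{x+e_i}$. Suppose that $z$ and the edges occurring in $J_i(g)$ lie in one half. These edges are distinct from their reflections, and $\mu_{\{z,\theta z\}}$ is $\theta$-invariant. So Cauchy–Schwarz gives
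$$\|\sigma_zJ_i(g)\|_\theta^2=\mu_{\{z,\theta z\}}\big[J_i(g)(M)\,J_i(g)(\theta M)\big]\le\mu_{\{z,\theta z\}}\big[J_i(g)^2\big].\tag{8}$$
If $z$ is adjacent to $\theta z$, adding the edge between them shows that the right side is at most $\mathbb E\,J_i(g)^2$.

The second consequence is the argument of [LT]. In a limit state, let $X_u$ be $\sigma_u$, $D_u$ or $\sigma_u\sigma_{u+e_1}-\frac1{2d}$. Let $\rho(v)$ be respectively $\langle\sigma_0\sigma_v\rangle$, $q(v)$ or $\Gamma(v)$. In the last two cases take $j\ne1$. For $u,u'$ in the half-space $\{x_j\ge1\}$ we have $\langle X_u\theta X_{u'}\rangle=\rho(u-\theta u')$; in the second case this uses $\theta D_u=-D_{\theta u}$. By (5),
$$|\rho(v)|\le\tfrac12\big(\rho(ne_j)+\rho(n'e_j)\big)$$
for positive odd $n,n'$ with $n+n'=2v_j$. So $\rho(ne_j)$ is convex along positive odd $n$. It is bounded, hence nonincreasing, and therefore
$$|\rho(v)|\le\rho(ne_j)\quad\text{for odd }n\text{ with }1\le n\le|v_j|.\tag{9}$$

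## 4. The upper bounds in Theorem 1

In Sections 4–7 we work in a fixed limit state. Let $G(y)\le K(1+|y|)^{2-d}$ be the Green function of simple random walk. The Fourier transform of $(1+\varepsilon)G$ is $(1-\gamma)^{-1}+(1+\gamma)^{-1}$, which is at least $(1-|\gamma|)^{-1}$.

Let $Q=\prod_j[-R_j,R_j]$ with integers $R_j\ge0$. The function $\prod_j\big(1-|y_j|/(2R_j+1)\big)_+$ has nonnegative Fourier transform, is at least $2^{-d}$ on $Q$, and vanishes off $2Q$. Testing (6) against it and using $C^\circ\ge0$ gives
$$\sum_{y\in Q}C^\circ(y)\le K\sum_{y\in2Q}(1+|y|)^{2-d}.\tag{10}$$
If all $R_i\le R$ with $R\ge1$, each slice $\{y_j=t\}$ contributes at most $KR$ to the right side. So for every $j$,
$$\sum_{y\in Q}C^\circ(y)\le K(R_j+1)R.\tag{11}$$

Given odd $x$, take $R_j=|x_j|$. By (2), $C^\circ(y)\ge C^\circ(x)$ on at least a fraction $2^{-d}$ of $Q$. If all coordinates but the $j$th are at least $\delta|x|$ in absolute value, (11) gives $C^\circ(x)\le K\delta^{1-d}|x|^{2-d}$.

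If $d=3$, each line parallel to the longest side of $Q$ contributes at most $K\log(1+|x|)$ to the right side of (10). This gives the logarithmic bound in (b).

In a close-packing limit, (3) and (11) give $C^\circ(ne_1)\le Kn^{-d}\cdot n^2$ for odd $n$. By (9), $C^\circ(x)\le C^\circ(ne_1)$, where $n$ is the largest odd integer not exceeding $|x|$. This is the upper bound in (a).

## 5. An uncertainty inequality

Let $N$ be a positive multiple of $4$. Define
$$\psi_0(t)=\min\{1,(2-|t|/N)_+\},\qquad\psi(t)=\tfrac14\big(2\psi_0(t)+\psi_0(t+1)+\psi_0(t-1)\big).$$
Then $\psi=1$ on $|t|\le N-1$, and $\psi=0$ on $|t|>2N$. Also $\psi_0\le2\psi$ and $\sum_t(-1)^t\psi(t)=0$.

Say that a finitely supported function is *smooth in direction $j$* if it is $\psi(x_j)$ times a function of the other coordinates. By Lemma 8,
$$\mu_A\big[J_i(f)^2\big]\le K\|f\|^2\quad\text{if }f\text{ is smooth in a direction }j\ne i.\tag{12}$$

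A perfect matching of $\mathbb Z^d\setminus A$ satisfies $\sum_i\big(J_i(x)-J_i(x-e_i)\big)=\varepsilon_x\mathbf 1_{x\notin A}$. If $\varphi$ is smooth in some direction, then $\sum_x\varepsilon_x\varphi(x)=0$, and summation by parts gives *Gauss's law*
$$\sum_iJ_i(\nabla_i\varphi)=\sum_{x\in A}\varepsilon_x\varphi(x).\tag{13}$$

Write $\psi(t+1)-\psi(t)=-\beta(t)+\beta(-1-t)$, where $\beta$ is supported in $[N-1,2N]$. Then $0\le\beta\le1/N$ and $\beta(3N-1-t)=\beta(t)$. Put
$$\chi(x)=\prod_{j\ge2}\psi(x_j),\qquad g(x)=\beta(x_1)\chi(x).$$
The mirror $x_1\mapsto3N-x_1$ changes the sign of $J_1(g)$.

Let $\nu$ be the uniform probability measure on $\{x\in(2\mathbb Z)^d:|x|\le N/4\}$. Let $\theta_0$ be the reflection $x_1\mapsto N+1-x_1$, and put
$$b_N=\sum_{x,y}\nu(x)\nu(y)\,C^\circ(x-\theta_0y).$$

**Proposition 9.** $\ b_N\cdot\mathbb E\,J_1(g)^2\ge(m/2d)^2$.

*Proof.* Put $\xi=\sum_x\nu(x)\sigma_x$ and $W(X,z)=\langle X\sigma_zJ_1(g)\rangle$. Gauss's law will show that $W$ is large for one position of the monomers. We then move them to a position where $W$ vanishes by symmetry. Throughout, $N$ is fixed and $R$ is an odd integer tending to infinity.

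Apply (13) with $\varphi(x)=\prod_j\psi(x_j)$ and an odd site $z$ whose coordinates are all at least $R$. Since $\varphi=1$ on the support of $\nu$ and $\varphi(z)=0$,
$$\sum_i\langle\xi\sigma_zJ_i(\nabla_i\varphi)\rangle=\langle\xi\sigma_z\rangle\ge m.$$
The left side splits into $2d$ terms, one for each face of the cube. Lattice symmetries fixing $0$ preserve $\xi$ and turn each term into $\pm W(\xi,z')$, with $z'$ an image of $z$. Hence there is an odd $z^0$ with all $|z^0_j|\ge R$ and
$$|W(\xi,z^0)|\ge m/2d.$$
Since $g$ and $\nu$ are even in $x_2$, we may assume $z^0_2\ge R$.

Define two odd and two even sites by
$$z^1=(\tfrac N2+1)e_1+(R+1)e_2,\qquad z^2=\tfrac{3N}2e_1+Re_2,$$
$$x^1=-Re_1+Re_3,\qquad x^2=\tfrac{3N}2e_1+(R+1)e_3.$$
We make four moves. In each, the listed half-space contains both positions of the moving monomer. Its complement contains the other monomer and all edges of $J_1(g)$.

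| Move | From | To | Half-space |
|---|---|---|---|
| 1 | $(\xi,z^0)$ | $(\xi,z^1)$ | $x_2>2N$ |
| 2 | $(\xi,z^1)$ | $(\sigma_{x^1},z^1)$ | $x_1\le N/2$ |
| 3 | $(\sigma_{x^1},z^1)$ | $(\sigma_{x^2},z^1)$ | $x_3>2N$ |
| 4 | $(\sigma_{x^2},z^1)$ | $(\sigma_{x^2},z^2)$ | $x_2>2N$ |

In moves 1, 3 and 4, a monomer moves between sites $y,y'$ of the same colour. By (5), (8) and (12), $W$ changes by at most $K\|g\|\,\|\sigma_y-\sigma_{y'}\|_\theta$. Here
$$\|\sigma_y-\sigma_{y'}\|_\theta^2=C^\circ(y-\theta y)+C^\circ(y'-\theta y')-2C^\circ(y-\theta y'),$$
which tends to $0$ because both sites recede from the reflection plane.

In move 2 the reflection is $\theta_0$. The same expansion gives $\|\xi-\sigma_{x^1}\|_{\theta_0}^2\to b_N$. The site $z^1$ is adjacent to $\theta_0z^1$, so (8) gives $\|\sigma_{z^1}J_1(g)\|_{\theta_0}^2\le\mathbb E\,J_1(g)^2$. Thus $W$ changes by at most $\big(b_N\,\mathbb E\,J_1(g)^2\big)^{1/2}+o(1)$.

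Finally, $W(\sigma_{x^2},z^2)=0$, because the mirror $x_1\mapsto3N-x_1$ fixes both monomers and reverses $J_1(g)$. Let $R\to\infty$. ∎

By (11), $b_N\le KN^{2-d}$. By (12), $\mathbb E\,J_1(g)^2\le KN^{d-2}$. Proposition 9 therefore gives both
$$b_N\ge cN^{2-d}\qquad\text{and}\qquad\mathbb E\,J_1(g)^2\ge cN^{d-2}.\tag{14}$$

## 6. The lower bound in Theorem 1

The points $x-\theta_0y$ in $b_N$ all lie in $e_1+(2\mathbb Z)^d$. Since (2) compares points only within a coset of $(2\mathbb Z)^d$, we first transfer (14) to the other odd cosets.

Let $s\in\{0,1\}^d$ be odd and put $v=s-e_1$. Since $v$ is even, $e^{\mathrm ik\cdot v}-1$ vanishes at $0$ and $\boldsymbol\pi$, and so $|e^{\mathrm ik\cdot v}-1|\le K(1-|\gamma|)^{1/2}$. The reflection of $\nu$ is a translate of $\nu$. By (6) and Cauchy–Schwarz,
$$\Big|\sum_{x,y}\nu(x)\nu(y)C^\circ(x-\theta_0y+v)-b_N\Big|\le K\int\frac{|\hat\nu|^2}{(1-|\gamma|)^{1/2}}\le K\|\nu\|\Big(\int\frac{|\hat\nu|^2}{1-|\gamma|}\Big)^{1/2}.$$
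The last integral is at most $2\sum_{x,y}\nu(x)\nu(y)G(x-y)\le KN^{2-d}$, and $\|\nu\|\le KN^{-d/2}$. So the difference is at most $KN^{1-d}$. Since $\nu\le KN^{-d}$, (14) gives, for $N\ge N_0(d)$,
$$\sum_{y\in s+(2\mathbb Z)^d,\ |y|\le3N}C^\circ(y)\ge cN^2.$$

By (11), the sites with $|y_j|\le\delta N$ for some $j$ contribute at most $K(\delta N+1)N$. Choose $\delta=\delta(d)$ small and enlarge $N_0$ so that this is at most half the lower bound. Then some $y\in s+(2\mathbb Z)^d$ has all $|y_j|>\delta N$ and $C^\circ(y)\ge cN^{2-d}$.

Given odd $x$, let $s$ represent its coset, and take the least allowed $N\ge\max\{N_0,|x|/\delta\}$. By the mirror inequality (2),
$$C^\circ(x)\ge C^\circ(y)\ge c|x|^{2-d}.$$
This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

Regard $\chi$ as a function on $H$. We first show that
$$cN^{d-2}\le\mathbb E\,D(\chi)^2\le KN^{d-2}.\tag{15}$$
Let $I_t=\sum_{x:\,x_1=t}\chi(x)J_1(x)$, so that $D(\chi)=I_0+I_{-1}$.

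Apply (13) with $A=\emptyset$ and $\varphi(x)=\chi(x)\psi(x_1)\mathbf 1_{x_1\ge1}$. It gives
$$I_0=J_1(g)-\sum_{i\ge2}J_i(\nabla_i\varphi).$$
For $i\ge2$, the function $\nabla_i\varphi$ is smooth in any direction $j\notin\{1,i\}$, and its squared norm is at most $KN^{d-2}$. So (12) gives $\mathbb EI_0^2\le KN^{d-2}$. By symmetry the same holds for $I_{-1}$. This is the upper bound in (15).

For the lower bound, the definition of $\psi$ gives $\beta(t)=\alpha(t)+\alpha(t+1)$, where
$$\alpha=\frac1{4N}\big(\mathbf 1_{[N,2N-1]}+\mathbf 1_{[N+1,2N]}\big),\qquad\sum_t\alpha(t)=\frac12.$$
Thus $J_1(g)=\sum_t\alpha(t)(I_t+I_{t-1})$. Each $I_t+I_{t-1}$ has the same second moment as $D(\chi)$. Hence $\mathbb E\,J_1(g)^2\le\frac14\mathbb E\,D(\chi)^2$, and (14) completes the proof of (15).

Now use the mirror identity (4). We have $\|\chi\|^2\ge cN^{d-1}$, and $\chi$ and $\chi(\cdot+v)$ have disjoint supports when $|v|>4N$. So (15) gives
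$$q_*+\sum_{|v|>4N}q(v)\le K/N.$$
It follows that $q_*=0$. Together with $\sum_vq(v)\le1$, this proves the upper tail bound.

Next, $\|\chi-\chi(\cdot+v)\|^2\le KN^{d-1}\min\{1,|v|^2/N^2\}$. So (4) and (15) give
$$\sum_vq(v)\min\{1,|v|^2/N^2\}\ge c/N.$$
Summing the upper tail bound over dyadic scales shows that the terms with $|v|<\delta N$ contribute at most $K\delta/N$. For small $\delta=\delta(d)$ we obtain $\sum_{|v|\ge\delta N}q(v)\ge c/N$. Taking the least allowed $N\ge R/\delta$ proves the lower tail bound.

Finally, let $n$ be odd. The two tail bounds give $\sum_{n\le|v|\le Kn}q(v)\ge c/n$. Since $H$ has dimension $d-1$, some $v$ with $|v|\ge n$ has $q(v)\ge cn^{-d}$. By symmetry we may assume $|v_2|\ge n$. Applying (9) first to $q$ and then to $\Gamma$,
$$cn^{-d}\le q(ne_2)=2\big(\Gamma(ne_2)-\Gamma(ne_2+e_1)\big)\le4\,\Gamma(ne_2).\qquad∎$$

## 8. Proof of Theorem 3

We work on the torus with $\lambda=0$. Call $\{x_1=t\}$ *layer* $t$, and put $\Phi_t=\sum_{x:\,x_1=t}J_1(x)$. Under $\mu_A$,
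$$\Phi_{t-1}-\Phi_t=\sum_{x\in A,\ x_1=t}\varepsilon_x.\tag{16}$$
The mirror $x_1\mapsto-x_1$ sends $\Phi_t$ to $-\Phi_{-1-t}$.

For a perfect matching all $\Phi_t$ equal $\Phi$. So $\mathbb E\Phi=0$, and $\Phi=J_1(S_2f)$ with $f\equiv1/(4L)$. Lemma 8 gives $\mathbb E\Phi^2\le KL^{d-2}$. It remains to prove the lower bound.

**Step 1: smeared monomers.** Put
$$\mathcal E(f)=L^{-d}\sum_{k\ne0,\boldsymbol\pi}\frac{|\hat f(k)|^2}{1-|\gamma(k)|}.$$
Suppose $f$ has sum zero and is supported on sites of one colour in a half. Then Lemma 7 and Cauchy–Schwarz give $\|\sum_xf(x)\sigma_x\|_\theta^2\le K\mathcal E(f)$.

For $k\ne0,\boldsymbol\pi$ we have $1-|\gamma(k)|\ge c\max\{\sin^2k_1,L^{-2}\}$. Hence, if $f$ is supported in one layer,
$$\mathcal E(f)\le KL\|f\|^2,\qquad\mathcal E\big(f-f(\cdot+2e_1)\big)\le K\|f\|^2.\tag{17}$$

Let $\ell=\lfloor L/8\rfloor$. Let $\xi_t$ be the average of $\sigma_x$ over odd $x$ in layer $t$ with $|x_2|\le\ell$. Let $\zeta_t$ be the average of $\sigma_z$ over even $z$ in layer $t$ with $|z_2-L/2|<\ell$. The weights in these averages have squared norm at most $KL^{1-d}$.

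**Step 2: monomers in adjacent layers produce little mean flux elsewhere.** Let $\omega=\langle\xi_1\zeta_0\Phi_{-1}\rangle$. We claim that $|\omega|\le KL^{-1/2}$.

Let $p=\ell^{-1}\mathbf 1\{2\le x_1\le\ell+1\}$. By (16), $\omega=\langle\xi_1\zeta_0J_1(p)\rangle$. By (16) and the mirror symmetry, $\langle\xi_{-1}\zeta_0J_1(p)\rangle=-\omega$. So
$$2\omega=\langle(\xi_1-\xi_{-1})\,\zeta_0\,J_1(p)\rangle.$$

Write $p=p_0+p_++p_-$, restricting $p$ to $|x_2|\le\ell$, to $\ell<x_2\le L/2$ and to $-L/2<x_2<-\ell$ respectively. Each piece is independent of $x_3$, so it equals $S_3$ applied to a quarter of itself. Each has squared norm at most $KL^{d-2}$.

Consider a product of one piece of the current, one smeared monomer, and one of the differences $\xi_1-\xi_{-1}$ or $\zeta_0-\zeta_2$. If a half separates the difference from the other two factors, then (5), (8), Lemma 8 and (17) bound its expectation in absolute value by
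$$KL^{(1-d)/2}L^{(d-2)/2}=KL^{-1/2}.$$

For $p_+$, the half $\{\ell<x_2\le\ell+L/2\}$ separates in this way. For $p_-$, use its image under $x_2\mapsto-x_2$. For $p_0$, the first of these halves lets us replace $\zeta_0$ by $\zeta_2$ at cost $KL^{-1/2}$. After that, the half $\{2\le x_1\le L/2+1\}$ separates $\zeta_2J_1(p_0)$ from $\xi_1-\xi_{-1}$. This proves the claim.

**Step 3: monomers in opposite layers produce mean flux $1/2$.** Suppose the odd monomer is in layer $L/2$ and the even one in layer $0$. The mirror fixes both, so $\Phi_{-1}$ and $-\Phi_0$ have the same mean. By (16), $\Phi_{-1}-\Phi_0=1$. Using Lemma 7 and (17),
$$\langle\xi_{L/2}\zeta_0\Phi_{-1}\rangle=\tfrac12\langle\xi_{L/2}\zeta_0\rangle=\tfrac12m_{L,0}+O(L^{2-d}).$$

**Step 4: conclusion.** By Steps 2 and 3, for large $L$ some even $z$ in layer $0$ satisfies
$$\langle(\xi_{L/2}-\xi_1)\,\sigma_z\Phi_{-1}\rangle\ge c.$$
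Apply (5) with the half $\{1\le x_1\le L/2\}$. By (17), $\|\xi_{L/2}-\xi_1\|_\theta^2\le KL^{2-d}$. Since $\theta z=z+e_1$, (8) gives $\|\sigma_z\Phi_{-1}\|_\theta^2\le\mathbb E\Phi^2$. Therefore $\mathbb E\Phi^2\ge cL^{d-2}$. ∎
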